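\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\val}{val}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\title{Abstract $d$-Rigidity and Free Elevations:\\ A Combinatorial Characterization in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Clinch, Jackson and Tanigawa determined the rank function of the maximal abstract $3$-rigidity matroid. This matroid is the free elevation of the rank $10$ matroid whose non-spanning circuits are the copies of $K_5$. We determine the rank function of the corresponding free elevation for $K_{d+2}$, for every $d$. We show that it is always an abstract $d$-rigidity matroid, that it satisfies the analogue of a conjecture of Dress, and that independence in it is in co-NP. For $d\le 9$ we deduce the $K_{d+2}$-sequence formula conjectured by Clinch, Jackson and Tanigawa, and hence Graver's conjecture that there is a unique maximal abstract $d$-rigidity matroid.
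\end{abstract}

\section{Introduction}

A graph is \emph{rigid in $\R^d$} if, when its vertices are placed generically in $\R^d$, every continuous motion which keeps the edge lengths fixed is a motion by congruences. The rigid graphs on $n$ vertices are the spanning sets of the \emph{generic rigidity matroid} $\mathcal R_{d,n}$ on $E(K_n)$. Maxwell's edge count describes this matroid when $d\le 2$, but not when $d\ge3$. We refer to \cite{GSS,W96} for background.

Graver \cite{G91} proposed to study $\mathcal R_{d,n}$ as a member of a larger class. A matroid on $E(K_n)$, $n\ge d+2$, is a \emph{$K_{d+2}$-matroid} if every copy of $K_{d+2}$ is a circuit. By a theorem of Nguyen \cite{N10}, Graver's \emph{abstract $d$-rigidity matroids} are exactly the $K_{d+2}$-matroids of rank $dn-\binom{d+1}2$. We compare matroids in the \emph{weak order}, writing $M\preceq N$ if every independent set of $M$ is independent in $N$. Graver conjectured that there is a unique maximal abstract $d$-rigidity matroid, and that it is $\mathcal R_{d,n}$. The second assertion fails for $d\ge4$, and Whiteley \cite{W96} conjectured that the maximal matroid is the $C^{d-2}_{d-1}$-cofactor matroid of spline theory.

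Clinch, Jackson and Tanigawa \cite{CJT1} proved Whiteley's conjecture for $d=3$. In \cite{CJT2} they found the rank function of the maximal matroid, using Crapo's theory of erections \cite{C70}. An \emph{erection} of a matroid $M$ of rank $k$ is a matroid of rank at most $k+1$ whose truncation to rank $k$ is $M$. There is a greatest erection in the weak order, the \emph{free erection}. Taking free erections until the rank stops increasing gives the \emph{free elevation} of $M$. For $n\ge d+3$, let $R_{d,n}$ be the matroid of rank $\binom{d+2}2$ on $E(K_n)$ whose non-spanning circuits are the copies of $K_{d+2}$. Call a sequence $(C_1,\dots,C_t)$ of edge sets of copies of $K_{d+2}$ a \emph{proper $K_{d+2}$-sequence} if no $C_i$ is contained in the union of its predecessors. The main result of \cite{CJT2} is that, for $d=3$, the free elevation of $R_{d,n}$, which is then the cofactor matroid, has rank function
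\begin{equation}\label{eq:seq}
F\mapsto\min\{|F\cup C_1\cup\dots\cup C_t|-t:(C_1,\dots,C_t)\text{ is a proper $K_{d+2}$-sequence}\}.
\end{equation}
It has very recently been shown that this matroid is $\mathcal R_{3,n}$ \cite{GM}, and that its rank can be computed in deterministic polynomial time \cite{Alg}.

Much less is known when $d\ge4$. Conjecture 8.1 of \cite{CJT2} states that \eqref{eq:seq} is the rank function of the free elevation for all $d$; see also \cite[Conjecture 6.2]{JT24}. It was left open there whether the free elevation is even an abstract $d$-rigidity matroid. Jackson and Tanigawa \cite{JT25} verified Graver's conjecture for $n\le d+6$, while several related maximality conjectures have turned out to be false \cite{BT,T26}.

We determine the rank function of the free elevation in every dimension. For a vertex set $X$, let $K(X)$ be the edge set of the complete graph on $X$. A \emph{$d$-system} is a possibly empty family $\cX$ of vertex sets, each of size at least $d+2$, such that
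\[
\Big|\bigcup_{X\in\cA}X\Big|\ge d+\sum_{X\in\cA}(|X|-d)\qquad\text{for all nonempty }\cA\subseteq\cX.
\]
Our main result, Theorem \ref{thm:main}, states that the free elevation of $R_{d,n}$ is an abstract $d$-rigidity matroid with rank function
\begin{equation}\label{eq:rank}
r(F)=\min\Big\{\Big|F\cup\bigcup_{X\in\cX}K(X)\Big|-\sum_{X\in\cX}\binom{|X|-d}2:\cX\text{ is a $d$-system}\Big\}.
\end{equation}
This gives a co-NP characterization of independence, even when $d$ is part of the input. When $F$ is a flat, the minimum is attained by the maximal cliques of size at least $d+2$ (Theorem \ref{thm:dress}). This extends the Dress formula of \cite[Theorem 6.3]{CJT2} to all $d$. In Theorem \ref{thm:nine} we deduce that, for $d\le9$, formula \eqref{eq:seq} holds and the free elevation is the unique maximal $K_{d+2}$-matroid. For $d\ge10$ the free elevation is maximal, so it is the only candidate in Graver's conjecture, but we do not prove uniqueness. Nor do we prove that it equals the cofactor matroid for $d\ge4$.

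The proof in \cite{CJT2} relies on the cofactor matrix, and no representation of the free elevation is known for $d\ge4$. We therefore have to prove directly that \eqref{eq:rank} is submodular. To do so we regard $d$-systems as special subspace arrangements. Arrangements can be uncrossed by taking kernels and quotients, and the difficulty is to return from an arrangement to a $d$-system without loss. This is done by Theorem \ref{thm:ineq}, an inequality for the dimensions of the pairwise intersections in an arrangement.

Several ingredients come from elsewhere. The inequalities defining a $d$-system are familiar from scene analysis \cite{W89} and discriminantal arrangements \cite{A99}. The degree formalism of Section \ref{sec:arr} is the Harder--Narasimhan theory of filtered vector spaces, as in \cite{FW}. The device of uncrossing until a constraint becomes tight is modelled on proofs of the GM-MDS theorem \cite{L18,YH}. The averaging in Section \ref{sec:seq} is a form of the rank contribution method of \cite{V25,JJV}.

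Section \ref{sec:arr} introduces arrangements, and Section \ref{sec:adm} relates them to set families. We prove the inequality in Section \ref{sec:ineq} and the rank formula in Section \ref{sec:char}. Section \ref{sec:seq} treats $K_{d+2}$-sequences, and Section \ref{sec:close} lists some open problems.

\section{Subspace arrangements}\label{sec:arr}

Fix a finite set $V$ and positive integers $d$ and $\delta$. Our applications use only $\delta=1$, but the induction needs all values. We write $a_+=\max\{a,0\}$.

An \emph{arrangement} is a finite-dimensional real vector space $P$ together with subspaces $P_v$, $v\in V$. A subspace $R$, a quotient $P/R$ and a direct sum $P\oplus P'$ are arrangements, with subspaces $R\cap P_v$, $(P_v+R)/R$ and $P_v\oplus P'_v$ respectively. In particular, each $P_v$ is an arrangement. A \emph{morphism} $\phi:P\to P'$ is a linear map with $\phi(P_v)\subseteq P'_v$ for all $v$.

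\paragraph{Degrees.}
Put $\deg P=\sum_v\dim P_v-d\dim P$. Then $\deg P=\deg R+\deg P/R$, the degree is supermodular on the subspaces of $P$, and every morphism $\phi$ satisfies
\begin{equation}\label{eq:mor}
\deg R\le\deg(R\cap\ker\phi)+\deg\phi(R).
\end{equation}
We say that $P$ is \emph{sparse} if all its subspaces have degree at most $0$. It is \emph{dense} if $\deg R<\deg P$ for all proper subspaces $R$, and \emph{weakly dense} if $\deg R\le\deg P$ for all $R$. By supermodularity, the subspaces of maximum degree are closed under sums and intersections. We denote the smallest one by $P^+$. Clearly $P^+$ is dense, and $P/R$ is sparse whenever $R$ has maximum degree.

\begin{lemma}\label{lem:basic}
Every morphism from a dense arrangement to a sparse one is zero. The image of a dense arrangement under a morphism is dense, and every dense subspace of $P$ lies in $P^+$. If $R$ and $P/R$ are both dense, both weakly dense or both sparse, then so is $P$.
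\end{lemma}
\begin{proof}
The first and last statements follow from \eqref{eq:mor}. For the others, apply the first statement to the maps into $I/I^+$, where $I$ is the image, and into $P/P^+$.
\end{proof}

We use this lemma without comment. A morphism $\phi$ is \emph{monic} if its kernel is sparse, or equivalently if $\deg R\le\deg\phi(R)$ for all $R$. Composites of monic morphisms are monic. A \emph{gauge} of $P$ is a linear functional with sparse kernel. The composite of a gauge with a monic morphism is a gauge, and a gauge of a nonzero dense arrangement is nonzero. By \eqref{eq:mor},
\begin{equation}\label{eq:gauge}
\deg P\le|W|-d\quad\text{if some nonzero gauge vanishes on $P_v$ for all $v\notin W$.}
\end{equation}

\paragraph{A quadratic count.}
Summing over all ordered pairs $(u,v)$, including those with $u=v$, we define
\[
\chi(P)=\sum_{u,v}\dim(P_u\cap P_v)-(2d+\delta)\sum_v\dim P_v+d(d+\delta)\dim P.
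\]
Equivalently, $\chi(P)=\sum_v\deg P_v-(d+\delta)\deg P$. This function is additive on direct sums.

A \emph{point} of $P$ is a one-dimensional subspace $x$. Its \emph{support} is $W_x=\{v:x\subseteq P_v\}$. We have $\deg x=|W_x|-d$ and $\chi(x)=(\deg x)(\deg x-\delta)$. We call $x$ \emph{heavy} if $\deg x\ge\delta$.

\begin{lemma}\label{lem:chi}
Let $T\subseteq R$ be subspaces of an arrangement $P$.
\begin{itemize}
\item[(a)] $\chi(P)=\chi(R)+\chi(P/R)-\sum_{u,v}\eta_{uv}$, where $\eta_{uv}\ge0$ is the codimension of the image of $P_u\cap P_v$ in $(P/R)_u\cap(P/R)_v$.
\item[(b)] $\chi(P)-\chi(R)\le\chi(P/T)-\chi(R/T)$.
\item[(c)] If $x$ is a point, then $\chi(P)=\chi(x)+\chi(P/x)-2|D|$, where $D$ is the set of unordered pairs $uv$ with $u,v\notin W_x$ and $x\subseteq P_u+P_v$.
\item[(d)] If $\deg S\le\mu\dim S$ for all subspaces $S$, with equality for $S=P$, then $\chi(P)\le\mu(\mu-\delta)\dim P$.
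\item[(e)] If $P$ is weakly dense, then $\chi(P)\le\chi(P^+)$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (a) is immediate from the definition. For (b), apply (a) to both sides, and note that the image of $P_u\cap P_v$ in $P/R$ lies in the image of $(P/T)_u\cap(P/T)_v$. When $R=x$, a dimension count gives $\eta_{uv}=1$ for $uv\in D$ and $\eta_{uv}=0$ otherwise, which proves (c). In (d) we have $\sum_v\deg P_v\le\mu\sum_v\dim P_v=\mu(d+\mu)\dim P$. Part (e) follows from (a), and from (d) applied to $P/P^+$ with $\mu=0$.
\end{proof}

The \emph{$t$-fold blow-up} of $P$ is obtained by repeating each $P_v$ exactly $t$ times and replacing $(d,\delta)$ by $(td,t\delta)$. It multiplies all degrees by $t$ and all values of $\chi$ by $t^2$.

Our next lemma allows us to assume that each $P_v$ is dense.

\begin{lemma}\label{lem:trim}
Let $\delta\ge2$ and let $P$ be dense. Then there is a dense arrangement $P'$, with $P'\subseteq P$ and $P'_v\subseteq P_v$ for all $v$, such that $\chi(P')\ge\chi(P)$ and each $P'_v$ is dense. Moreover, $P$ and $P'$ have the same heavy points, with the same supports.
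\end{lemma}
\begin{proof}
We apply the following two operations for as long as possible. Each decreases $\dim P+\sum_v\dim P_v$.

Choose a proper subspace $R$ which minimizes $\mu=\deg(P/R)/\dim(P/R)$. Then $\mu>0$. If $\mu<\delta$, replace $P$ by $R$. The choice of $R$ implies that $R$ is dense and that $\deg S\le\mu\dim S$ for all $S\subseteq P/R$. Hence $R$ contains all heavy points, and $\chi(R)\ge\chi(P)$ by Lemma \ref{lem:chi}(a),(d).

If $\mu\ge\delta$ and some $P_v$ is not dense, replace $P_v$ by $P_v^+$. A quotient of dimension $k$ still has degree at least $(\delta-1)k$, so the arrangement remains dense. Heavy points in $P_v$ are dense, so they lie in $P_v^+$. Put $c=\dim P_v-\dim P_v^+$. Since $\deg P_v\le\deg P_v^+$, the first sum in the definition of $\chi$ decreases by at most $2dc$. The second term increases by $(2d+\delta)c$, so $\chi$ increases.
\end{proof}

\section{Admissible families}\label{sec:adm}

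Let $\cW$ be a finite indexed family of subsets of $V$, and let $\cW_v$ be the subfamily of sets containing $v$. For nonempty $\cA\subseteq\cW$ put
\begin{equation}\label{eq:s}
s(\cA)=\Big|\bigcup_{W\in\cA}W\Big|-d-\sum_{W\in\cA}(|W|-d)=d(|\cA|-1)-\sum_v(|\cA_v|-1)_+.
\end{equation}
We say that $\cW$ is \emph{admissible} if $s(\cA)\ge0$ for all such $\cA$. Thus a $d$-system is an admissible family of sets of size at least $d+2$. Two members of an admissible family have at most $d$ common elements. Deleting elements from members preserves admissibility.

Let $L(\cW)$ be the arrangement $\R^{\cW}$, with basis $(e_W)_{W\in\cW}$ and coordinate subspaces $\R^{\cW_v}$. Let $Z(\cA)$ be its subspace of vectors which are supported on $\cA$ and have coordinate sum zero. Then $\deg Z(\cA)=-s(\cA)$.

\begin{lemma}\label{lem:Z}
Let $\mu$ be rational, and suppose that $\deg Z(\cA)\le\mu(|\cA|-1)$ for all nonempty $\cA\subseteq\cW$. Then $\deg T\le\mu\dim T$ for all subspaces $T$ of $Z(\cW)$. In particular, $Z(\cW)$ is sparse if $\cW$ is admissible.
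\end{lemma}
\begin{proof}
After a blow-up we may assume that $e=d+\mu$ is an integer. Regard the $\cW_v$ as subsets of an abstract set $\cW$. We must show that the inequalities $\sum_v(|\cA\cap\cW_v|-1)_+\le e(|\cA|-1)$ imply $\sum_v\dim(T\cap Z(\cW_v))\le e\dim T$. For fixed $V$ and $e$, choose a counterexample with $|\cW|$ minimum and then $\sum_v|\cW_v|^2$ maximum. Clearly $|\cW|\ge2$.

Suppose that equality holds for some $\cA$ with $2\le|\cA|<|\cW|$. Then the hypothesis holds for $\cA$, and also for the set $\cW'$ obtained by identifying the elements of $\cA$. Summing the coordinates in $\cA$ gives a morphism $Z(\cW)\to Z(\cW')$ with kernel $Z(\cA)$, and \eqref{eq:mor} gives a contradiction.

Suppose next that $\cW_u$ and $\cW_v$ intersect and are incomparable. Replace them by their union and intersection. The left side of the hypothesis increases by at most one, and is unchanged if $|\cA|=1$ or $\cA=\cW$. So the hypothesis still holds. The left side of the conclusion does not decrease, and this contradicts our choice.

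Hence the maximal sets $\cA_1,\dots,\cA_k$ among those $\cW_v$ different from $\cW$ are disjoint. The conclusion holds for the subspaces of $Z'=\bigoplus_iZ(\cA_i)$, by minimality and \eqref{eq:mor}. At most $e$ elements $v$ have $\cW_v=\cW$, and all others have $Z(\cW_v)\subseteq Z'$. So the conclusion for $T\cap Z'$ implies the conclusion for $T$.
\end{proof}

\begin{lemma}\label{lem:heavy}
Let $w$ be a gauge of $P$, and let $\cW$ be the family of supports of the heavy points of $P$. Then $\cW$ is admissible. There is a monic morphism $\iota:L(\cW)\to P$ which sends $e_{W_x}$ to the vector of $x$ on which $w$ takes the value $1$.
\end{lemma}
\begin{proof}
No heavy point lies in $\ker w$, so $\iota$ is defined for any finite set of heavy points. Suppose that such a set is not admissible. Choose a subfamily $\cA$ with $|\cA|\ge2$ which maximizes $\deg Z(\cA)/(|\cA|-1)$. This ratio is positive, so $Z(\cA)$ is dense by Lemma \ref{lem:Z}. Since $\iota$ maps $Z(\cA)$ into the sparse space $\ker w$, it maps $Z(\cA)$ to zero. Then distinct points coincide, which is absurd. It follows that there are at most $|V|$ heavy points and that $\cW$ is admissible. Finally, $\ker\iota\subseteq Z(\cW)$ is sparse.
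\end{proof}

For an arrangement $P$ with a gauge we can now define
\[
h(P)=\sum_{x\text{ heavy}}\chi(x)=\chi(L(\cW)).
\]
We have
\begin{equation}\label{eq:h}
h(A)\le h(P)\quad\text{if there is a monic morphism }A\to P.
\end{equation}
Indeed, each heavy point of $A$ maps onto a heavy point $y$ of $P$. The supports of the heavy points $x$ which map onto $y$ form an admissible family of subsets of $W_y$. Hence $\sum_x\deg x\le\deg y$, and so $\sum_x\chi(x)\le\chi(y)$.

We end this section with two constructions. The first replaces an arrangement by one whose map to a given target factors through the heavy points. The second uses several such factorizations to split a morphism.

\begin{lemma}\label{lem:pull}
Let $\pi:A\to Q$ be a morphism of dense arrangements. Suppose that $Q$ has a gauge, and let $\iota:L(\cW)\to Q$ be as in Lemma \ref{lem:heavy}. Put
\[
A'=\{(a,b)\in A\oplus L(\cW):\pi a=\iota b\}^+,\qquad J=(A\oplus L(\cW))/A'.
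\]
Then the projection $A'\to A$ is monic. The arrangement $J$ is dense, has a gauge, satisfies $\deg J\le\deg Q$, and has a heavy point if $Q$ does. If $\chi(J)\le h(J)$, then $\chi(A')\ge\chi(A)$.
\end{lemma}
\begin{proof}
The kernel of the projection lies in $0\oplus\ker\iota$. Since $L(\cW)$ is a direct sum of dense points, $J$ is dense. The map $(a,b)\mapsto\pi a-\iota b$ induces a monic morphism $J\to Q$, and the image of each $e_W$ spans a heavy point of $J$. By Lemma \ref{lem:chi}(a), $\chi(A)+h(Q)\le\chi(A')+\chi(J)$. The last statement now follows from \eqref{eq:h}.
\end{proof}

\begin{lemma}\label{lem:split}
Let $\pi:A\to P$ be a morphism, where each $A_v$ is dense. Let $\cW$ be admissible and let $w^1,\dots,w^m$ be a basis of $P^*$. Suppose that $w^k\pi=\sum_{W\in\cW}w^k_W$ for each $k$, where $w^k_W\in A^*$ vanishes on $A_v$ for all $v\notin W$. Define linear maps $\pi_W:A\to P$ by $w^k\pi_W=w^k_W$. Then $\pi=\sum_W\pi_W$, each $\pi_W$ is a morphism, and $\pi_W(A_v)=0$ for $v\notin W$.
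\end{lemma}
\begin{proof}
We only need to show that $\pi_W(A_v)\subseteq P_v$. The map $a\mapsto\sum_We_W\otimes(\pi_Wa+P_v)$ sends $A_v$ into $Z(\cW)\otimes(P/P_v)$, and sends $A_u\cap A_v$ into $Z(\cW_u)\otimes(P/P_v)$. It is therefore a morphism from $A_v$ to a direct sum of copies of $Z(\cW)$. The source is dense and the target is sparse, so the map is zero.
\end{proof}

To find suitable bases, call a subset of a nonzero real vector space \emph{large} if it is not contained in finitely many proper subspaces. Nonempty open sets are large, and large sets contain a basis. If a large set is divided into finitely many classes, then one of the classes is large.

\section{An inequality for arrangements}\label{sec:ineq}

This section is devoted to the following result.

\begin{theorem}\label{thm:ineq}
If $P$ is dense and has a gauge, then $\chi(P)\le h(P)$.
\end{theorem}

We will use induction on the degree. When $P$ has a heavy point $x$, we show that $P/x$ splits as a direct sum and treat the summands separately. When it has none, we uncross the subspaces $P_v$. The next lemma will account for the interaction between the summands.

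\begin{lemma}\label{lem:biclique}
Let $(B_y,C_y)$ be finitely many pairs of subsets of $V$ such that $B_y\cap C_y=\emptyset$ and the sets $C_y$ are pairwise disjoint. Then the union of the complete bipartite graphs between $B_y$ and $C_y$ has at least $\sum_y\sum_{j=1}^{|B_y|}(|C_y|-j)_+$ edges.
\end{lemma}
\begin{proof}
Direct the edges from $B_y$ to $C_y$. This gives $\sum_y|B_y||C_y|$ distinct arcs. Let $\Gamma$ be the graph on $V$ of pairs which are joined in both directions. It suffices to show that $\Gamma$ has at most $\sum_y\sum_{j=1}^{|B_y|}\min\{|C_y|,j\}$ edges.

Delete the vertices of $\Gamma$ one at a time, always choosing a vertex $v$ of minimum degree in the current graph. Charge each current edge $vu$ to the index $y$ with $u\in C_y$. If such an edge is charged to $y$, then all neighbors of $u$, including $v$, lie in $B_y$. So the current degree of $u$, and hence that of $v$, is at most the number $j$ of remaining vertices of $B_y$. Thus this step charges at most $\min\{|C_y|,j\}$ edges to $y$, and it decreases $j$ by one.
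\end{proof}

\subsection{Arrangements with a heavy point}

\begin{lemma}\label{lem:point}
Fix $V$, $d$, $\delta\ge2$ and $N\ge0$. Suppose that Theorem \ref{thm:ineq} holds for all arrangements of degree at most $N$. Then it holds for every $P$ which has a heavy point $x$ with $\deg P/x\le N$.
\end{lemma}
\begin{proof}
Choose a counterexample $(P,x)$ for which $\bar P=P/x$ has minimum degree. By Lemma \ref{lem:trim} we may assume that each $P_v$, and hence each $\bar P_v$, is dense. Clearly $\bar P\ne0$.

\begin{claim}\label{cl:private}
Fewer than $\deg x$ elements $v$ satisfy $P_v=x$.
\end{claim}
\begin{proof}
Otherwise, form $P^\circ$ by replacing $\deg x$ of these subspaces by $0$. In $P^\circ$ the point $x$ has degree $0$ and the quotient by $x$ is still $\bar P$. So $P^\circ$ is weakly dense of degree at most $N$, and it has a gauge. Lemma \ref{lem:chi}(e) and our hypothesis give $\chi(P^\circ)\le h(P^\circ)=h(P)-\chi(x)$. But $\chi(P^\circ)=\chi(P)-\chi(x)$ by Lemma \ref{lem:chi}(c), a contradiction.
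\end{proof}

\begin{claim}\label{cl:sum}
The arrangement $\bar P$ is a direct sum $Q_1\oplus\dots\oplus Q_q$ of nonzero arrangements, with $q\ge2$.
\end{claim}
\begin{proof}
Let $\bar n$ be the number of $v$ with $\bar P_v\ne0$. By \eqref{eq:gauge} and Claim \ref{cl:private}, $\deg P<\bar n+\deg x-d$. Let $w\in\bar P^*$ be any functional which is nonzero on every nonzero $\bar P_v$. Then $\deg\ker w=\deg\bar P-(\bar n-d)<0$. Let $T$ be the largest subspace of $\ker w$ of maximum degree, and put $Q=\bar P/T$. Since $\deg T\ge0$, we have $T\ne\ker w$. So $Q$ is dense, $\dim Q\ge2$ and $\deg Q\le N$. Every nonzero subspace of $\ker w/T$ has negative degree, so $w$ induces a gauge of $Q$.

Apply Lemma \ref{lem:pull} to the quotient map $P\to Q$. Since $\deg J\le N$, we obtain $\chi(A')\ge\chi(P)>h(P)\ge h(A')$. The arrangement $A'$ contains the heavy point $x\oplus0$, so $\deg A'\ge\deg P$ by the choice of $P$. The kernel of the projection $A'\to L(\cW)$ lies in the preimage of $T$ in $P$. This preimage is weakly dense, of degree $\deg P-\deg Q$. Hence \eqref{eq:mor} gives $\deg Q\le\deg L(\cW)$. Applying \eqref{eq:mor} to $\iota$, we see that $\iota$ is surjective, $\deg L(\cW)=\deg Q$ and $\deg\ker\iota=0$.

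If $\cA\subseteq\cW$ and $|\cA|\ge2$, then $\iota(Z(\cA))$ is a nonzero subspace of $\ker w/T$, so $\deg Z(\cA)<0$. Thus Lemma \ref{lem:Z} applies with some $\mu<0$, and $\ker\iota=0$. As $\iota$ is bijective and the degrees agree, it is an isomorphism of arrangements. Therefore $|\cW|\ge2$ and $w=\sum_{W\in\cW}w_W$, where each $w_W\in\bar P^*$ is nonzero and vanishes on $\bar P_v$ for $v\notin W$.

The possible functionals $w$ form a large set, so we can find a basis of $\bar P^*$ whose members all give the same family $\cW$. Lemma \ref{lem:split} expresses the identity of $\bar P$ as a sum of nonzero endomorphisms $\pi_W$. For $W\ne W'$, the map $\pi_W\pi_{W'}$ vanishes on $\bar P_v$ unless $v\in W\cap W'$. As $|W\cap W'|\le d$, the quotient of $\bar P$ by its kernel has degree at most $0$, and so is zero. Thus the $\pi_W$ are orthogonal idempotents which preserve every $\bar P_v$. Their images give the required decomposition.
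\end{proof}

Each $Q_i$ is dense and nonzero, so $\deg Q_i<\deg\bar P$. Let $R_i$ be the preimage of $Q_i$ in $P$. For $U\subseteq V$, let $R_i^U$ be the arrangement on the space $R_i$ with subspaces
\[
R_i\cap P_v\quad(v\in U),\qquad R_i\cap(P_v+x)\quad(v\notin U).
\]
The point $x$ is heavy in $R_i^U$, and the quotient by $x$ is $Q_i$. Hence $R_i^U$ is dense. Fix a gauge $\epsilon$ of $P$.

\begin{claim}\label{cl:pack}
There are pairwise disjoint sets $U_1,\dots,U_q$ such that $\epsilon$ restricts to a gauge of each $R_i^{U_i}$.
\end{claim}
\begin{proof}
Put $H_i=R_i\cap\ker\epsilon$. Since $H_i$ maps bijectively to $Q_i$, the sum of the $H_i$ is direct. Let $\deg_U$ denote the degree in $R_i^U$, and put $g_i(U)=\max\{\deg_UT:T\subseteq H_i\}$. Then $g_i(V)=0$, and adding an element to $U$ decreases $g_i(U)$ by zero or one. Comparing the contributions of each $v$ gives
\[
\deg_UT+\deg_{U'}T'\le\deg_{U\cap U'}(T+T')+\deg_{U\cup U'}(T\cap T').
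\]
So $g_i$ is supermodular, and $\rho_i(U)=g_i(\emptyset)-g_i(U)$ is the rank function of a matroid on $V$. Pairwise disjoint bases of these matroids will do. By the matroid union theorem \cite[Section 11.3]{Ox}, they exist if $\sum_i(\rho_i(V)-\rho_i(U))\le|V\setminus U|$ for all $U$. The left side equals $\sum_ig_i(U)$.

Choose $T_i\subseteq H_i$ attaining $g_i(U)$, and put $T=\bigoplus_iT_i\subseteq\ker\epsilon$. Since $T\cap P_v$ has codimension at most one in $T\cap(P_v+x)$, the degree of $T$ in $P$ is at least $\sum_ig_i(U)-|V\setminus U|$. It is also at most $0$, and the claim follows.
\end{proof}

Write $R'_i=R_i^{U_i}$. By the choice of $P$, we have $\chi(R'_i)\le h(R'_i)$. Let $Y_i$ be the set of heavy points of $R'_i$ other than $x$. The sets $Y_i$ are disjoint, and we let $Y$ be their union. For $y\in Y_i$, let $W'_y$ and $t_y$ be the support and degree of $y$ in $R'_i$.

Put $\varphi(t)=t(t-\delta)$ for $t\ge\delta$, and $\varphi(t)=0$ otherwise. Let $D$ be the set of pairs defined by $P$ and $x$ in Lemma \ref{lem:chi}(c). The corresponding set for $R'_i$ is contained in $D\cap K(U_i)$. Cancelling the contribution of $x$ from $\chi(R'_i)\le h(R'_i)$ therefore gives $\chi(Q_i)\le2|D\cap K(U_i)|+\sum_{y\in Y_i}\varphi(t_y)$. Summing over $i$ and using Lemma \ref{lem:chi}(c) for $P$, we obtain
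\begin{equation}\label{eq:sum}
\chi(P)\le\chi(x)+\sum_{y\in Y}\varphi(t_y)-2|D^*|,\qquad\text{where }D^*=D\setminus\bigcup_iK(U_i).
\end{equation}

The support of $x$ in $R'_i$ is $W_x\cup(V\setminus U_i)$, and its complement is $U_i\setminus W_x$. By Lemma \ref{lem:heavy}, for each $Y'\subseteq Y_i$ the union of the sets $W'_y$, $y\in Y'$, has at least $\sum_{y\in Y'}t_y$ elements in $U_i\setminus W_x$. Also $W'_y\cap U_i=W_y\cap U_i$. Hall's theorem now gives disjoint sets
\[
C_y\subseteq(W_y\cap U_i)\setminus W_x,\qquad|C_y|=t_y\qquad(y\in Y_i).
\]
As the $U_i$ are disjoint, all the sets $C_y$, $y\in Y$, are disjoint.

For $y\in Y_i$ put $B_y=W'_y\setminus W_y$. If $v\in B_y$, then $y$ lies in $P_v+x$ but not in $P_v$. So $v\notin U_i\cup W_x$ and $x\subseteq P_v+y$. It follows that $uv\in D^*$ for all $u\in C_y$. The degree of $y$ in $P$ is $t_y-|B_y|$, and $\varphi(t)-\varphi(t-1)\le2(t-1)_+$ for all integers $t$. Hence Lemma \ref{lem:biclique} gives
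\[
\sum_{y\in Y}\big(\varphi(t_y)-\varphi(\deg y)\big)\le2\sum_{y\in Y}\sum_{j=1}^{|B_y|}(t_y-j)_+\le2|D^*|.
\]
Together with \eqref{eq:sum}, this yields $\chi(P)\le\chi(x)+\sum_{y\in Y}\varphi(\deg y)\le h(P)$, a contradiction.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{thm:ineq}]
By taking a $2$-fold blow-up we may restrict attention to $\delta\ge2$. We prove by induction on $j$ that the theorem holds whenever $\deg P\le j\delta$, simultaneously for all $V$, $d$ and $\delta\ge2$. When $j=0$ we have $P=0$.

Assume the statement for $j$. In the rest of the proof, a \emph{counterexample} is a counterexample to the statement for $j+1$, with any parameters. By Lemma \ref{lem:point} with $N=j\delta$, a counterexample has no heavy point. Suppose that counterexamples exist, and let $m$ be their minimum dimension. Then $m\ge2$, since a dense point which is not heavy has $\chi<0$.

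\begin{claim}\label{cl:tight}
Let $P$ be any counterexample of dimension $m$. The set of gauges $w$ for which some subspace $T$ satisfies $0\ne T\subsetneq\ker w$ and $\deg T=0$ is not large.
\end{claim}
\begin{proof}
Given such a gauge $w$, choose $T$ and put $Q=P/T$. Then $Q$ is dense, $w$ induces a gauge of $Q$, $\deg Q=\deg P$ and $2\le\dim Q<m$. In particular $\chi(Q)\le h(Q)$. Let $\cW$ be the family of supports of the heavy points of $Q$.

Suppose that $|\cW|\le1$. Let $R/T$ be the heavy point of $Q$ if there is one, and otherwise put $R=T$. By Lemma \ref{lem:chi}(b), $\chi(P)-\chi(R)\le\chi(Q)-h(Q)\le0$. The subspace $R$ is proper and weakly dense, so $R^+$ is a counterexample of smaller dimension by Lemma \ref{lem:chi}(e). Hence $|\cW|\ge2$. Since $\deg L(\cW)\le\deg Q\le(j+1)\delta$, it follows that
\begin{equation}\label{eq:small}
|W|-d\le j\delta\qquad\text{for all }W\in\cW.
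\end{equation}

Now suppose that the set in the claim is large. Then it contains a basis $w^1,\dots,w^m$ of $P^*$ whose members give quotients $Q^1,\dots,Q^m$ with the same family $\cW$. Starting with $A=P$, apply Lemma \ref{lem:pull} to the composite $A\to P\to Q^k$ and replace $A$ by $A'$, for $k=1,\dots,m$ in turn. At each step $J$ has a heavy point and degree at most $(j+1)\delta$, so $\chi(J)\le h(J)$. Finally apply Lemma \ref{lem:trim}. We obtain a monic morphism $\pi:A\to P$ such that $A$ and all $A_v$ are dense and $\chi(A)>0$. Moreover, each $w^k\pi$ is the sum of the coordinates of a morphism $A\to L(\cW)$. Lemma \ref{lem:split} gives $\pi=\sum_W\pi_W$.

List the members of $\cW$ as $W_1,\dots,W_q$. Put $A^0=A$ and $A^i=(A^{i-1}\cap\ker\pi_{W_i})^+$. Then $A^q$ is a dense subspace of $\ker\pi$, so $A^q=0$. The quotient $J_i=A^{i-1}/A^i$ is dense, and $\pi_{W_i}$ induces a monic morphism $J_i\to P$. Hence $h(J_i)=0$, and $J_i$ has a gauge which vanishes on $(J_i)_v$ for $v\notin W_i$. By \eqref{eq:gauge} and \eqref{eq:small}, $\deg J_i\le j\delta$. The induction hypothesis and Lemma \ref{lem:chi}(a) now give $\chi(A)\le\sum_i\chi(J_i)\le0$, a contradiction.
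\end{proof}

Fix $V,d,\delta$ for which there is a counterexample of dimension $m$. Among these counterexamples choose $P$ with $\deg P$ minimum and then $\sum_v(\dim P_v)^2$ maximum. By Lemma \ref{lem:trim}, each $P_v$ is dense.

\begin{claim}\label{cl:laminar}
If $P_u\cap P_v\ne0$, then $P_u\subseteq P_v$ or $P_v\subseteq P_u$.
\end{claim}
\begin{proof}
Suppose not. To \emph{uncross} $P_u$ and $P_v$ is to replace them by $P_u+P_v$ and $P_u\cap P_v$. This increases the degree of each subspace $R$ by an integer $\Delta(R)\ge0$, and $\Delta(P)=0$. It increases $\chi$ by $2\sum_{z\ne u,v}\Delta(P_z)\ge0$.

For a rational number $\theta=a/t\in[0,1]$, form $P^\theta$ from the $t$-fold blow-up of $P$ by uncrossing $a$ disjoint pairs of copies of $P_u$ and $P_v$. Then $\chi(P^\theta)\ge t^2\chi(P)>0$. The degree function of $P^\theta$ is $t\deg_\theta$, where $\deg_\theta=\deg+\theta\Delta$.

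The gauges of $P$ form an open set, since Grassmannians are compact and dimensions of intersections are upper semicontinuous. By Claim \ref{cl:tight}, there is a large set $\mathcal G$ of gauges $w$ which are nonzero on $P_u\cap P_v$ and satisfy $\deg T<0$ whenever $0\ne T\subsetneq\ker w$. Note that $\Delta(\ker w)=0$ for $w\in\mathcal G$. We may assume that the finite set $\{(\deg T,\Delta(T)):0\ne T\subsetneq\ker w\}$ is the same for all $w\in\mathcal G$. The following conditions hold at $\theta=0$:
\begin{itemize}
\item[(i)] $\deg_\theta R<\deg P$ for all proper subspaces $R$;
\item[(ii)] $\deg_\theta x<\delta$ for all points $x$;
\item[(iii)] $\deg_\theta T<0$ whenever $w\in\mathcal G$ and $0\ne T\subsetneq\ker w$.
\end{itemize}
They amount to finitely many linear inequalities in $\theta$ with integer coefficients.

Suppose that one of them fails somewhere in $[0,1]$, and take the least such $\theta$. It is rational, and all the inequalities hold weakly there. Thus $P^\theta$ is weakly dense, every $w\in\mathcal G$ is a gauge of $P^\theta$, and $h(P^\theta)=0$. By Lemma \ref{lem:chi}(e), $(P^\theta)^+$ is a counterexample, so it equals $P^\theta$ by the choice of $m$. Hence (i) holds. Counterexamples have no heavy points, so (ii) holds. So (iii) fails, and then it fails for every $w\in\mathcal G$. This contradicts Claim \ref{cl:tight} for $P^\theta$.

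Therefore (i)--(iii) hold at $\theta=1$. Uncrossing $P_u$ and $P_v$ in $P$ itself then gives a counterexample with the same degree and a larger value of $\sum_v(\dim P_v)^2$, a contradiction.
\end{proof}

Let $c$ be the number of $v$ with $P_v=P$. The kernel of a gauge contains a point, so $c\le d$. Let $S_1,\dots,S_k$ be the distinct maximal subspaces among those $P_v$ different from $P$. They meet pairwise in $0$ by Claim \ref{cl:laminar}. They span $P$, since the quotient by their sum has degree at most $0$. So $\ell=\sum_i\dim S_i-m\ge0$. Comparing $\chi(P)$ with $\chi(\bigoplus_iS_i)$ term by term gives
\[
\sum_i\chi(S_i)-\chi(P)=\ell\big(c^2-(2d+\delta)c+d(d+\delta)\big)=\ell(d-c)(d+\delta-c)\ge0.
\]
Each $S_i$ is a proper dense subspace of $P$, so $\chi(S_i)\le0$ by the choice of $m$. Hence $\chi(P)\le0$, and this final contradiction proves the theorem.
\end{proof}

\section{Combinatorial characterization}\label{sec:char}

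From now on $V=V(K_n)$ with $n\ge d+2$, and $\delta=1$. We identify an edge set $F$ with the graph it induces. We write $F[U]=F\cap K(U)$ and $F-v=F[V\setminus\{v\}]$, and let $d_F(v)$ be the degree of $v$ in $F$. For a $d$-system $\cX$ put
\[
K(\cX)=\bigcup_{X\in\cX}K(X),\qquad\nu(\cX)=\sum_{X\in\cX}\binom{|X|-d}2,\qquad\val(F,\cX)=|F\cup K(\cX)|-\nu(\cX).
\]
Let $r(F)=\min_{\cX}\val(F,\cX)$, as in \eqref{eq:rank}.

\subsection{Submodularity}

Theorem \ref{thm:ineq} lets us uncross two $d$-systems.

\begin{lemma}\label{lem:uncross}
For any $d$-systems $\cX,\cY$ there are $d$-systems $\cU,\cW$ such that each member of $\cW$ is contained in $X\cap Y$ for some $X\in\cX$ and $Y\in\cY$, and
\[
\nu(\cX)+\nu(\cY)\le\nu(\cU)+\nu(\cW)-|K(\cU)\setminus(K(\cX)\cup K(\cY))|.
\]
\end{lemma}
\begin{proof}
The arrangement $S=L(\cX)\oplus L(\cY)$ is dense, and $\chi(S)=2\nu(\cX)+2\nu(\cY)$. Let $\sigma$ and $\tau$ be the sums of the $\cX$-coordinates and of the $\cY$-coordinates. Put $R=(\ker(\sigma+\tau))^+$. Then $R$ and $S/R$ are dense, and $\sigma+\tau$ induces a gauge of $S/R$. Also $\sigma$ is a gauge of $R$, because its kernel in $R$ lies in $Z(\cX)\oplus Z(\cY)$.

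Let $\cW$ and $\cU$ consist of the supports of size at least $d+2$ of points of $R$ and $S/R$ respectively. They are $d$-systems by Lemma \ref{lem:heavy}. Theorem \ref{thm:ineq} gives $\chi(R)\le2\nu(\cW)$ and $\chi(S/R)\le2\nu(\cU)$.

On a heavy point of $R$ we have $\sigma=-\tau\ne0$. So the point has a nonzero $\cX$-coordinate and a nonzero $\cY$-coordinate, and its support lies in some $X\cap Y$. If $uv\in K(\cU)\setminus(K(\cX)\cup K(\cY))$, then $S_u\cap S_v=0$ but $(S/R)_u\cap(S/R)_v\ne0$. Hence $\eta_{uv}=\eta_{vu}\ge1$, and Lemma \ref{lem:chi}(a) gives the required inequality.
\end{proof}

\begin{lemma}\label{lem:matroid}
The function $r$ is the rank function of an abstract $d$-rigidity matroid $\cM_{d,n}$. For all $F$ and $v$,
\begin{equation}\label{eq:zero}
r(F)\ge r(F-v)+\min\{d,d_F(v)\}.
\end{equation}
\end{lemma}
\begin{proof}
Given a $d$-system $\cX$, form a $d$-system $\cX'$ by deleting $v$ from all members and discarding sets of size $d+1$. If $\cX_v=\emptyset$, then $\val(F,\cX)-\val(F-v,\cX')=d_F(v)$. Otherwise this difference is at least
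\[
\Big|\bigcup_{X\in\cX_v}X\Big|-1-\sum_{X\in\cX_v}(|X|-d-1)=s(\cX_v)+d-1+|\cX_v|\ge d.
\]
This proves \eqref{eq:zero}. Deleting all the vertices in turn also shows that $r\ge0$. Clearly $r$ is monotone and $r(F)\le|F|$.

Let $\cX$ and $\cY$ attain the minimum for $F$ and $F'$, and take $\cU,\cW$ from Lemma \ref{lem:uncross}. Put $G=F\cup K(\cX)$ and $G'=F'\cup K(\cY)$. Then $K(\cW)\subseteq G\cap G'$, so
\[
\val(F\cup F',\cU)+\val(F\cap F',\cW)\le|G\cup G'|+|G\cap G'|-\nu(\cX)-\nu(\cY)=r(F)+r(F').
\]
Thus $r$ is submodular, and is a matroid rank function.

If $|X|\ge d+2$, then \eqref{eq:zero} and the $d$-system $\{X\}$ give $r(K(X))=d|X|-\binom{d+1}2$. In particular $K_{d+2}$ is dependent. Its proper subsets are independent by \eqref{eq:zero}. So $\cM_{d,n}$ is a $K_{d+2}$-matroid of rank $dn-\binom{d+1}2$.
\end{proof}

\subsection{The rank function of the free elevation}

We first describe the flats of $\cM_{d,n}$.

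\begin{theorem}\label{thm:dress}
Let $F$ be a flat of $\cM_{d,n}$, and let $\cX$ be the family of maximal cliques of $F$ of size at least $d+2$. Then $\cX$ is a $d$-system and
\[
r(F)=|F|-\sum_{X\in\cX}\binom{|X|-d}2.
\]
In particular, every cyclic flat of $\cM_{d,n}$ is a union of copies of $K_{d+2}$.
\end{theorem}
\begin{proof}
Let $\cX'$ be a $d$-system with $\val(F,\cX')=r(F)$. Adding an edge of $K(\cX')$ to $F$ does not increase the rank, so $K(\cX')\subseteq F$. Suppose that some clique $Y$ of size $d+2$ lies in no member of $\cX'$. Lemma \ref{lem:uncross}, applied to $\cX'$ and $\{Y\}$, then has $\cW=\emptyset$. It gives $\val(F,\cU)\le|F|-\nu(\cX')-1<r(F)$, which is impossible.

So every clique of size $d+2$ lies in a member of $\cX'$. Distinct members share at most $d$ vertices, so two such cliques with $d+1$ common vertices lie in the same member. Hence every larger clique also lies in a member, and $\cX'=\cX$. Finally, if $e\in F\setminus K(\cX)$, then $\val(F\setminus\{e\},\cX)=r(F)-1$, so $e$ lies in no circuit of $F$.
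\end{proof}

By \eqref{eq:zero}, $K(U)$ is a flat for every $U\subseteq V$. So with $F$ and $\cX$ as above, $F[U]$ is a flat, and Theorem \ref{thm:dress} gives
\begin{equation}\label{eq:induced}
|F[U]|-r(F[U])=\sum_{X\in\cX}\binom{(|X\cap U|-d)_+}2.
\end{equation}

\begin{lemma}\label{lem:compare}
Let $M$ be a $K_{d+2}$-matroid on $E(K_n)$ and let $k$ be an integer. If $r_M(F)\ge r(F)$ whenever $r(F)<k$, then $r_M(F)\le r(F)$ whenever $r(F)\le k$.
\end{lemma}
\begin{proof}
It suffices to consider flats $F$ of $\cM_{d,n}$, and we use induction on $|F|$. If $F$ is a complete graph, the result holds because a $K_{d+2}$-matroid on $m\ge d+2$ vertices has rank at most $dm-\binom{d+1}2$ \cite[Lemma 4.1]{CJT2}, and smaller complete graphs are independent in $\cM_{d,n}$.

Otherwise, choose non-adjacent vertices $u,v$ of $F$. By \eqref{eq:zero}, $r(F-u-v)<k$. No clique contains both $u$ and $v$, so submodularity, induction and \eqref{eq:induced} give
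\begin{align*}
r_M(F)&\le r_M(F-u)+r_M(F-v)-r_M(F-u-v)\\
&\le r(F-u)+r(F-v)-r(F-u-v)=r(F).\qedhere
\end{align*}
\end{proof}

We can now prove our main result.

\begin{theorem}\label{thm:main}
Let $d\ge1$ and $n\ge d+3$. The free elevation of $R_{d,n}$ is $\cM_{d,n}$. Thus it is an abstract $d$-rigidity matroid, and its rank function is
\[
r(F)=\min\Big\{|F\cup K(\cX)|-\sum_{X\in\cX}\binom{|X|-d}2:\cX\text{ is a $d$-system}\Big\}.
\]
It is maximal among the $K_{d+2}$-matroids on $E(K_n)$.
\end{theorem}
\begin{proof}
Let $M_k$ be the matroid with rank function $\min\{r,k\}$, and put $k_0=\binom{d+2}2$. By \eqref{eq:zero}, every circuit of $\cM_{d,n}$ has minimum degree at least $d+1$. So its circuits with at most $k_0$ edges are the copies of $K_{d+2}$, and $M_{k_0}=R_{d,n}$.

Let $k_0\le k\le r(E(K_n))$, and let $M$ be any erection of $M_k$. Then $M$ and $\cM_{d,n}$ have the same independent sets of size at most $k$. So $M$ is a $K_{d+2}$-matroid which satisfies the hypothesis of Lemma \ref{lem:compare}. As $M$ has rank at most $k+1$, that lemma gives $M\preceq M_{k+1}$. Since $M_{k+1}$ is itself an erection of $M_k$, it is the free erection. Hence the free elevation is $\cM_{d,n}$.

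If $M$ is a $K_{d+2}$-matroid with $\cM_{d,n}\preceq M$, then Lemma \ref{lem:compare} applies for every $k$, so $M=\cM_{d,n}$.
\end{proof}

\begin{corollary}\label{cor:conp}
Given $d$, $n$ and $F\subseteq E(K_n)$, the problem of deciding whether $F$ is independent in $\cM_{d,n}$ belongs to co-NP.
\end{corollary}
\begin{proof}
A $d$-system $\cX$ with $\val(F,\cX)<|F|$ certifies dependence, and it has at most $n/2$ members. By Hall's theorem, $\cX$ is admissible if and only if, for each $X_0\in\cX$, there are pairwise disjoint sets $C_X\subseteq X\setminus X_0$ with $|C_X|=|X|-d$, one for each $X\ne X_0$. This can be checked by bipartite matching.
\end{proof}

\section{\boldmath Proper $K_{d+2}$-sequences}\label{sec:seq}

We use Theorem \ref{thm:dress} to verify \cite[Conjecture 8.1]{CJT2} in dimensions up to nine.

\begin{theorem}\label{thm:nine}
Let $d\le9$ and $n\ge d+2$. Then the rank function of $\cM_{d,n}$ is given by \eqref{eq:seq}. Moreover, $\cM_{d,n}$ is the unique maximal $K_{d+2}$-matroid, and the unique maximal abstract $d$-rigidity matroid, on $E(K_n)$.
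\end{theorem}

Together with the maximality of the $C_2^1$-cofactor matroid \cite{CJT1}, the case $d=3$ gives the rank formula of \cite[Theorem 5.7]{CJT2}.

The next two lemmas hold for all $d$. In both, $F$ is a flat of $\cM_{d,n}$ and $\cX$ is its family of maximal cliques of size at least $d+2$. For $S\subseteq V$, let $\cX_S$ be the family of members which contain $S$.

\begin{lemma}\label{lem:link}
Let $\cA=\cX_S$ have at least two members, and let $U$ be their union.
\begin{itemize}
\item[(a)] $\sum_{u\in U}s(\cA_u)<(d+1)s(\cA)$. In particular $s(\cA)\ge1$.
\item[(b)] If $|\cA|\ge3$, then $s(\cA)\ge2$.
\end{itemize}
\end{lemma}
\begin{proof}
Every maximal clique of $F[U]$ contains $S$, so those of size at least $d+2$ are the members of $\cA$. The flat $F[U]$ is properly contained in $K(U)$, so
\[
|K(\cA)|-\nu(\cA)\le r(F[U])<d|U|-\binom{d+1}2.
\]
Summing the first expression in \eqref{eq:s} gives $\sum_{u\in U}s(\cA_u)=2|K(\cA)|-(d-1)|U|-\sum_{X\in\cA}|X|(|X|-d)$. Hence
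\[
(d+1)s(\cA)-\sum_{u\in U}s(\cA_u)=2\Big(d|U|-\binom{d+1}2-|K(\cA)|+\nu(\cA)\Big)>0,
\]
which proves (a). It follows that no $d$-set $S'$ lies in two members of $\cX$. Otherwise the members of $\cX_{S'}$ would meet pairwise in exactly $S'$, and we would have $s(\cX_{S'})=0$.

Suppose that $|\cA|\ge3$ and $s(\cA)=1$. Applying (a) to $\cA$ and to the families $\cA_u=\cX_{S\cup\{u\}}$ shows that at most $d$ vertices lie in two or more members of $\cA$. By \eqref{eq:s}, $\sum_u(|\cA_u|-1)_+=d(|\cA|-1)-1$. So there are exactly $d$ such vertices, and all but one member of $\cA$ contains all of them. This contradicts the previous paragraph.
\end{proof}

Call a vertex $v$ \emph{good} if $\cX_v$ can be ordered so that each member has at most $d+1$ vertices in the union of its predecessors.

\begin{lemma}\label{lem:bad}
If $v$ is not good, then $|\cX_v|\ge4$ and $s(\cX_v)\ge3$.
\end{lemma}
\begin{proof}
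Put $\cA=\cX_v$. There is a nonempty $\cB\subseteq\cA$ in which every member has at least $d+2$ vertices in the union of the others. Clearly $|\cB|\ge3$. If $|\cB|=3$, then the vertices lying in at least two members of $\cB$ form a clique. This clique lies in a member of $\cX$, which meets each member of $\cB$ in more than $d$ vertices and so equals all three. Hence $|\cB|\ge4$.

Choose four members of $\cB$. By Lemma \ref{lem:link}, a vertex $u$ with $|\cA_u|\ge2$ lies in at most $2s(\cA_u)$ of these four. Each of the four contains at least $d+2$ such vertices. So $\sum_us(\cA_u)\ge2(d+2)$, and Lemma \ref{lem:link}(a) gives $s(\cA)>2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nine}]
We show by induction on $|F|$ that every flat $F$ contains a proper $K_{d+2}$-sequence of length $|F|-r(F)$. We may assume that $\cX\ne\emptyset$. Let $U$ be the union of its members.

We first find a good vertex in $U$. This is trivial if $|\cX|=1$. Otherwise Lemma \ref{lem:link}(a), with $S=\emptyset$, gives
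\[
\sum_{v\in U}\Big(s(\cX_v)+(d+1)\sum_{X\in\cX_v}\frac{|X|-d}{|X|}\Big)<(d+1)|U|.
\]
By Lemma \ref{lem:bad}, a vertex which is not good contributes at least $3+8(d+1)/(d+2)$ to the left side. This is at least $d+1$ when $d\le9$. Hence some $v\in U$ is good.

Let $X_1,\dots,X_q$ be an ordering of $\cX_v$ as in the definition. Choose a $(d+1)$-set $S_i\subseteq X_i$ which contains $v$ and $X_i\cap(X_1\cup\dots\cup X_{i-1})$. Start with the sequence given by induction for $F-v$. For $i=1,\dots,q$ in turn, append the sets $K(S_i\cup\{u\})$ for $u\in X_i\setminus S_i$. Each contains a new edge $uv$, so the sequence remains proper. We have appended $\sum_i(|X_i|-d-1)$ sets, so by \eqref{eq:induced} the length is now $|F|-r(F)$.

Applying this to the closure of an arbitrary edge set shows that the function \eqref{eq:seq} is at most $r$. By \cite[Lemma 3.3]{CJT2}, it is an upper bound on the rank function of every $K_{d+2}$-matroid. So it equals $r$, and $M\preceq\cM_{d,n}$ for every $K_{d+2}$-matroid $M$.
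\end{proof}

\section{Problems and Remarks}\label{sec:close}

\begin{enumerate}
\item By Theorem \ref{thm:main}, there is a unique maximal abstract $d$-rigidity matroid if and only if \eqref{eq:rank} bounds the rank function of every abstract $d$-rigidity matroid. We have not been able to decide this for $d\ge10$. The number $9$ in Theorem \ref{thm:nine} comes from the crude estimates in Lemma \ref{lem:bad}, and we do not expect it to be sharp. We make no claim that \eqref{eq:seq} and \eqref{eq:rank} agree in all dimensions.

\item If Whiteley's conjecture holds in dimension $d$, then \eqref{eq:rank} is the rank function of the $C_{d-1}^{d-2}$-cofactor matroid. For $d\le9$ the two statements are equivalent, by Theorem \ref{thm:nine}. We do not know whether $\cM_{d,n}$ is representable over some field for all $n$ when $d\ge4$.

\item Corollary \ref{cor:conp} gives short certificates of dependence only. It would be interesting to find short certificates of independence, or a polynomial time algorithm for \eqref{eq:rank}, when $d\ge4$.
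\end{enumerate}

\end{document}
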